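# Posterior Sampling for Minimax Regret without Logarithmic Factors in Markov Decision Processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the regret of controlling an unknown Markov decision process with $S$ states, $A$ actions and diameter $D$ for $T$ steps. The classical lower bound of order $\sqrt{DSAT}$ has been matched only up to logarithmic factors. For posterior sampling under a general prior, the known bounds lose a polynomial factor as well. We expand the error of a sampled model to first order, weight each state–action pair by its sensitivity and variance, and bound the remainder by the error itself. For every prior, posterior sampling with restarts then has Bayesian regret $O(\sqrt{DSAT})$ plus a term polylogarithmic in $T$. Hence the minimax expected regret is $\Theta(\sqrt{DSAT})$, with universal constants, once $T$ exceeds a polynomial in $D,S,A$. The same proof gives the optimal leading order for unmodified posterior sampling in episodic problems.

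## I. Introduction

Admitting jobs to a queue, ordering inventory and scheduling maintenance all amount to controlling a Markov chain whose transition probabilities must be learned during operation. The price of learning is the regret: the reward lost over $T$ steps relative to the best long-run average.

Jaksch, Ortner and Auer [2] proved a lower bound of order $\sqrt{DSAT}$ for Markov decision processes (MDPs) of diameter $D$. Here $D$ is the largest, over pairs of states, of the least expected time needed to travel from one to the other. Their upper bound was $\widetilde O(DS\sqrt{AT})$, where $\widetilde O$ hides logarithms. Zhang and Ji [3], Boone and Zhang [4], and Zamir, Zurek and Chen [5] obtained the leading term $\widetilde O(\sqrt{HSAT})$, where $H\le D$ bounds the span of the optimal bias. To our knowledge, every upper bound has logarithmic factors in its leading term, so the exact order of the minimax regret has remained open. The same is true of episodic problems [6], [7].

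A second question concerns posterior sampling [8], which draws a model from the posterior and follows its optimal policy for a while. For general priors, Osband, Russo and Van Roy [9] and Ouyang et al. [10] proved Bayesian regret bounds of the form $\widetilde O(HS\sqrt{AT})$ in the episodic and average-reward settings. Better dependence on $S$ has been obtained for independent Dirichlet priors [11] and for optimistic modifications of the procedure [12], [13]. We know of no bound of order $\sqrt{HSAT}$, even with logarithms, for average-reward posterior sampling under a general prior.

Both questions are settled for bandits. Audibert and Bubeck [14] removed the logarithm from the minimax bound, and Bubeck and Liu [15] did so for posterior sampling. For MDPs, Zurek and Chen [16] determined the sample complexity of finding a near-optimal policy up to constants. Removing logarithms is not automatic: a recent preprint [17] shows that the bandit rate is unattainable in the horizon-free episodic model.

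Our first-order expansion resembles that of Li, Xu, Peng and Chen [1], who rank the nodes of a network by their stationary probabilities. They linearize the equilibrium equation and treat the posterior error as a normal variable, with each parameter's variance scaled by its sensitivity. We give a finite-sample bound of similar form for controlled chains. Up to additive terms that are polynomial in the problem size and in $\log T$, we prove the following for every prior.

- With bias span at most $H$, periodic posterior sampling has regret $O(\sqrt{HSAT}\log(eHSAT))$.
- With diameter at most $D$, posterior sampling with restarts has regret $O(\sqrt{DSAT})$. This determines the minimax regret up to a universal constant for large $T$.
- Over $K$ episodes of length $H$, with stage-dependent transitions, unmodified posterior sampling has regret $O(\sqrt{H^3SAK})$.

Several ideas are borrowed. Splitting the error at the true value function is due to Azar, Osband and Munos [6]. Self-bounding the variance of a difference of value functions appears in [18] and [5]. The way we remove the logarithm extends the argument of [15]. Hellinger changes of measure are used as in [19], the return routine follows R-max [20], and the passage from Bayesian to minimax regret follows [21].

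Section II sets up the problem. Section III expands the posterior error, and Section IV analyzes the sampling procedure. Section V derives the three results above, and Section VI concludes.

## II. Problem Formulation

A model $M$ assigns to each pair $z=(s,a)$ a joint law for a reward in $[0,1]$ and a next state. Write $r_z$ for the mean reward and $P_z$ for the law of the next state. The true model is drawn from a known prior, and no independence between pairs is assumed.

Fix $H\ge1$. We assume that every model in the support of the prior has a number $g\in[0,1]$, a function $u$ with values in $[0,H]$, and a policy $\pi$, all chosen measurably, such that
$$
g+u(s)=\max_a\{r_{s,a}+P_{s,a}u\},\qquad\text{with the maximum attained at }a=\pi(s).\tag{1}
$$
In a weakly communicating MDP, (1) has a solution with $g$ the optimal average reward [22], and $H$ bounds the span of the bias $u$. If the diameter is at most $D$, we can take $H=D$. Indeed, (1) gives $u(s)\ge P_{s,a}u-1$ for every $a$, so following a fastest policy to $s'$ gives $u(s)\ge u(s')-D$.

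Divide $T=K\tau$ steps into $K$ blocks of length $\tau\ge H$. Let $\mathcal D_k$ be the data from the first $k-1$ blocks. *Posterior sampling* draws $M_k$ from the posterior given $\mathcal D_k$ and follows its policy $\pi^k$ throughout block $k$. A superscript $k$ refers to $M_k$, and symbols without it refer to $M$. The only property of the posterior that we use is that
$$
M\text{ and }M_k\text{ are independent and identically distributed given }\mathcal D_k.\tag{2}
$$

Let $y_k$ be the first state of block $k$. In the *continuing* version, $y_k$ is the state where the previous block ended. In the *restarted* version, $y_k$ is a fixed state $s_0$. We call a restarted problem *episodic* if $g=0$ in every model and every block ends in a state where $u$ vanishes in every model. Set $b=0$ in the episodic case and $b=H$ otherwise.

With $R_t$ the reward at step $t$, we bound
$$
\mathcal R\triangleq\mathbb E\sum_{k=1}^K\Big[u(y_k)+\tau g-\sum_{t\in\text{block }k}R_t\Big].
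$$
This equals the Bayesian regret in the episodic case. In general it is at least $\mathbb E[Tg-\sum_tR_t]$.

We write $\lesssim$ for inequality up to a universal constant, use $C,C_0$ for universal constants, and set
$$
L\triangleq\log(eHSAT),\qquad \Lambda\triangleq\sqrt{HT/(SA)},\qquad U\triangleq SA\Lambda=\sqrt{HSAT}.
$$
The pair used at step $t$ is $z_t=(s_t,a_t)$. We abbreviate $r_t=r_{z_t}$ and $P_t=P_{z_t}$, and write $\operatorname{Var}_t$ and $\operatorname{sd}_t$ for variance and standard deviation under $P_t$. Within a sum over $t$, the index $k$ denotes the block containing $t$.

For each pair, fix a list of outcomes that are independent given $M$, and let its $i$th visit read the $i$th entry. Let $\hat r_{z,n}$ and $\hat P_{z,n}$ be the empirical quantities from the first $n$ entries. Let $n_k(z)$ count the visits to $z$ before block $k$, and put $n_t=n_k(z_t)$.

A step is *fresh* if it is the $i$th visit to its pair and $i\le2n_t$. Summing the harmonic series for each pair gives
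$$
\sum_{t\text{ fresh}}1/n_t\lesssim SAL.\tag{3}
$$

## III. Posterior of the Average Reward

For motivation, suppose that the chain of $\pi$ is irreducible, with stationary law $\mu$. Differentiating the equilibrium equation, as in [1], gives $d\mu\,(I-P)=\mu\,dP$. Multiplying by $u$ and using (1) yields
$$
dg=\mu\,(dr+dP\,u).
$$
To first order, a transition row therefore matters only in the direction $u$. For a model $\bar M$, we accordingly define
$$
\xi_z(\bar M,n)\triangleq\bar r_z-\hat r_{z,n}+(\bar P_z-\hat P_{z,n})\bar u,\qquad
\sigma_z(\bar M)^2\triangleq1+\operatorname{Var}_{\bar P_z}(\bar u),
$$
and write $\sigma_z=\sigma_z(M)$. The proofs use an exact version of this expansion and do not need irreducibility.

### A. First-Order Expansion

Put $w_k\triangleq u^k-u$ and $e_t\triangleq r^k_{z_t}-r_t+(P^k_{z_t}-P_t)u^k$. Equation (1) for $M_k$ gives
$$
g^k+u^k(s_t)=r_t+P_tu^k+e_t.\tag{4}
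$$
When $n_t\ge1$,
$$
e_t=\xi_{z_t}(M_k,n_t)-\xi_{z_t}(M,n_t)+(\hat P_{z_t,n_t}-P_t)w_k.\tag{5}
$$
The last term is the second-order remainder.

A *cutting rule* inspects each step after $z_t$ is chosen and before its outcome is seen. It may discard that step and the rest of its block. Such rules are used only in the analysis. Given one, let $\sum'$ denote summation over retained steps, let $\nu$ be the expected number of cut blocks, and put $\mathcal E\triangleq\mathbb E\sum'|e_t|$.

**Theorem 1.** *In any model, from any state and under any policy, the expected sum of $\sigma_{z_t}^2$ over $\tau$ steps is at most $4H\tau$. Moreover, for every cutting rule,*
$$
\mathcal R\le\mathbb E{\sum}'e_t+bK+2\tau\nu,\tag{6}
$$
$$
\mathbb E{\sum}'\operatorname{Var}_t(w_k)\lesssim H(\mathcal E+bK+\tau\nu).\tag{7}
$$

*Proof.* If $f$ takes values in $[0,c]$, then
$$
\operatorname{Var}_t(f)\le P_tf^2-f(s_t)^2+2c\,(f(s_t)-P_tf)^+.\tag{8}
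$$
The first two terms telescope in expectation. For $f=H-u$, equation (1) gives $f(s_t)-P_tf\le1$. The expected sum of $\sigma_{z_t}^2$ is therefore at most $\tau+H^2+2H\tau\le4H\tau$.

Now fix a block $k$, restrict $\sum'$ to it, and let $x_k$ be the state where its retained part ends. By (2), $u(y_k)+\tau g$ and $u^k(y_k)+\tau g^k$ have the same expectation. Summing (4) gives
$$
\mathbb E\Big[u^k(y_k)+{\sum}'(g^k-R_t)\Big]=\mathbb E\Big[{\sum}'e_t+u^k(x_k)\Big].
$$
If the block is not cut, then $u^k(x_k)\le b$. If it is cut, then $u^k(x_k)\le\tau$ and the discarded steps contribute at most $\tau$. Summing over blocks proves (6).

Subtracting (1) for $M$ from (4) gives
$$
w_k(s_t)-P_tw_k\le e_t+g-g^k.\tag{9}
$$
Apply (8) to $f=H+w_k$, which takes values in $[0,2H]$. The contribution of block $k$ to the left side of (7) is at most
$$
\mathbb E[f(x_k)^2-f(y_k)^2]+4H\,\mathbb E{\sum}'|e_t|+4H\tau\,\mathbb E(g-g^k)^+.
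$$

In the episodic case the last term vanishes. By (2), $\mathbb Ef(y_k)=H$, so $\mathbb Ef(y_k)^2\ge H^2$. Also $f(x_k)=H$ unless the block is cut. The first term is thus at most $3H^2\Pr(\text{cut})$.

Otherwise the first term is at most $4H^2=4Hb$. Condition on $(\mathcal D_k,M,M_k)$, sum (9) over retained steps, and use $g^k-g\le1$ on discarded steps. Under this conditioning,
$$
\tau(g^k-g)^+\le\mathbb E{\sum}'|e_t|+2b+\tau\Pr(\text{cut}).
$$
By (2), $(g-g^k)^+$ and $(g^k-g)^+$ have the same unconditional expectation. Summing over blocks proves (7) in both cases. ∎

**Remark 1.** The total variance of $u$ can be of order $HT$. By (7), that of $w_k$ is only $H$ times a quantity of the size of the regret bound. This lets us pay a factor $S$ for the remainder without changing the leading term.

### B. Bounds of Normal Type

For large $i$, the process $i\,\xi_z(M,i)/\Lambda$ resembles a Brownian motion at a time of order at most $i\sigma_z^2/\Lambda^2$. We replace this normal approximation by an envelope valid at all sample sizes.

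Put $\varphi(v)=v^{1/3}+v^{2/3}$. Let $X_z(\bar M,n)$ be the least $x\ge1$ such that
$$
i\,|\xi_z(\bar M,i)|\le x\Big[HL+\Lambda\,\varphi\big(i\sigma_z(\bar M)^2/\Lambda^2\big)\Big]\qquad\text{for }1\le i\le n.\tag{10}
$$
Write $X_z=X_z(M,T)$. Let $\eta(p,q)=\|\sqrt p-\sqrt q\|_2$ be the Hellinger distance.

**Theorem 2.** *For every $z$, $\mathbb E[X_z^9\mid M]\lesssim1$. There is also an event $\mathcal G$ of probability at least $1-e^{-10L}$ on which, for all $k$ and $z$ with $n=n_k(z)\ge1$ and both $\bar M\in\{M,M_k\}$,*
$$
X_z(\bar M,n)\le C_0L,\qquad
|\xi_z(\bar M,n)|\lesssim\sigma_z(\bar M)\sqrt{\frac Ln}+\frac{HL}n,\qquad
\eta(\hat P_{z,n},\bar P_z)^2\lesssim\frac{SL}n.\tag{11}
$$

*Proof.* Given $M$, the variable $i\,\xi_z(M,i)$ is a sum of $i$ independent centered terms. Each is bounded by $2H$ and has variance at most $2\sigma_z^2$. By the maximal form of Bernstein's inequality, with probability at least $1-2e^{-y}$,
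$$
\max_{i\le n}i\,|\xi_z(M,i)|\lesssim\sigma_z\sqrt{ny}+Hy.\tag{12}
$$
Let $x\ge1$. For each $2^j\le2T$, apply (12) with $n=2^j$ and $y=x+|\log v_j|$, where $v_j=2^j\sigma_z^2/\Lambda^2$. The failure probabilities sum to at most $8e^{-x}$.

Since $1\le\sigma_z\le2H$, we have $|\log v_j|\lesssim L$. Also $\sqrt{v(1+|\log v|)}\lesssim\varphi(v)$ and $\varphi(2v)\le2\varphi(v)$. Hence $\Pr(X_z>Cx\mid M)\le8e^{-x}$. This gives the moment bound and the first part of (11) for $M$.

The second part follows from (12) with $y=CL$. For the third, Bernstein's inequality gives $|\hat p-p|\lesssim\sqrt{pL/n}+L/n$ for each transition probability $p$. This implies $(\sqrt{\hat p}-\sqrt p)^2\lesssim L/n$. Take a union bound over pairs, next states and $n\le T$.

For fixed $k$, statement (11) depends only on $(\bar M,\mathcal D_k)$. By (2), it has the same probability for $M_k$ as for $M$. A union bound over $k$ finishes the proof. ∎

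Since $|e_t|\le2H$ and $\eta^2\le2$, the complement of $\mathcal G$ contributes $O(1)$ to expected sums of these quantities. We absorb this contribution below.

Let $f$ have range at most $2H$, and center it under $q$. Then $\|\sqrt p\,f\|_2\le\|\sqrt q\,f\|_2+2H\eta$, where $\eta=\eta(p,q)$. Together with Cauchy–Schwarz, this gives
$$
\operatorname{sd}_p(f)\le\operatorname{sd}_q(f)+2H\eta,\qquad
|(p-q)f|\le2\eta\,(\operatorname{sd}_q(f)+H\eta).
$$
For $n_t\ge1$, define $\zeta_t\triangleq\operatorname{sd}_t(w_k)+H\sqrt{SL/n_t}$. On $\mathcal G$ we obtain
$$
\eta(P^k_{z_t},P_t)^2\lesssim\frac{SL}{n_t},\qquad
\sigma_{z_t}(M_k)\le\sigma_{z_t}+C\zeta_t,\qquad
|(\hat P_{z_t,n_t}-P_t)w_k|\lesssim\zeta_t\sqrt{\frac{SL}{n_t}}.\tag{13}
$$
Substituting (11) and (13) into (5) gives
$$
|e_t|\lesssim\sigma_{z_t}\sqrt{L/n_t}+\zeta_t\sqrt{SL/n_t}.\tag{14}
$$

## IV. Dynamic Sampling for Markov Decision Processes

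Let $\sum''$ denote summation over steps that are both retained and fresh. By (3) and (7),
$$
\mathcal Z\triangleq\mathbb E{\sum}''\zeta_t^2\lesssim H(\mathcal E+bK+\tau\nu)+H^2S^2AL^2.\tag{15}
$$
Theorem 1 also gives $\mathbb E\sum_t\sigma_{z_t}^2\le4HT$. Thus (3), (14) and Cauchy–Schwarz yield
$$
\mathbb E{\sum}''|e_t|\lesssim LU+\sqrt{S^2AL^2\mathcal Z}.\tag{16}
$$

**Theorem 3.** *For every prior, in both the continuing and the restarted version,*
$$
\mathcal R\lesssim L\sqrt{HSAT}+HS^2AL^2+bK+\tau SAL.
$$

*Proof.* Use the *doubling rule*, which cuts a block at its first step that is not fresh. In a cut block, some count rises from $n$ to at least $2n+1$. Hence $\nu\lesssim SAL$. All retained steps are fresh, so (15) and (16) give
$$
\mathcal E\lesssim LU+HS^2AL^2+\sqrt{HS^2AL^2(\mathcal E+bK+\tau\nu)}.
$$
It follows that $\mathcal E\lesssim LU+HS^2AL^2+bK+\tau\nu$. Now apply (6). ∎

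The main obstacle to removing $L$ is selection. The policy $\pi^k$ favors pairs on which $M_k$ is too optimistic, so $X_z(M_k,n)$ may be large on the pairs it visits. We will compare its actual visits with those it would make in $M_k$. By (2), the latter can be exchanged for the visits of the true optimal policy in the true model. Given $M$, their expected numbers do not depend on the sampling noise.

**Theorem 4.** *Consider the restarted version with $\tau\le2\Lambda$ and $bK\le2U$. For every prior,*
$$
\mathcal R\lesssim\sqrt{HSAT}+H^3S^2AL^{12}.
$$

*Proof.* Note that $\tau SA\le2U$. If $U\le H^3S^2AL^{11}$, the claim follows from Theorem 3. We therefore assume
$$
H^3S^2AL^{11}\le U\tag{17}
$$
and prove $\mathcal R\lesssim U$.

*Step 1: steps that are not fresh.* Put $m=\lceil H^2SL\rceil$. Cut a block at the first step at which some pair receives its $m$th visit overall. Then $\nu\le SA$, so by (6) it suffices to prove $\mathbb E\sum'e_t\lesssim U$.

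Suppose the $i$th visit to a pair is not fresh. Then $2n_t<i\le n_t+\tau$, so $i<2\tau$. Each pair therefore has fewer than $2\tau$ such steps. Those with $n_t\ge m$ satisfy $|e_t|\lesssim1$ on $\mathcal G$, by (14). Each pair also has fewer than $m$ retained steps with $n_t<m$, and these satisfy $|e_t|\le2H$.

The retained steps that are not fresh thus contribute at most a constant times $SA(\tau+Hm)\lesssim U$ to $\mathcal E$. Solving (15) and (16) as before, and using (17), we obtain the rough bounds
$$
\mathcal E\lesssim LU,\qquad\mathcal Z\lesssim HLU.\tag{18}
$$
It remains to sum the three terms of (5) over retained fresh steps.

*Step 2: the remainder.* By (3), (13), (18) and (17), its expected contribution is at most a constant times
$$
\sqrt{S^2AL^2\mathcal Z}\lesssim\sqrt{HS^2AL^3\,U}\le U.
$$

*Step 3: the term of the true model.* Let $N_z$ be the total number of visits to $z$, and put $V_z=N_z\sigma_z^2/\Lambda^2$. By Theorem 1,
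$$
\mathbb E\sum_zV_z\le4HT/\Lambda^2=4SA.\tag{19}
$$
A fresh $i$th visit has $i/2\le n_t\le i$. Also $\sum_{i\le N_z}\varphi(i\sigma_z^2/\Lambda^2)/i\le3\varphi(V_z)$. Hence (10) gives
$$
{\sum}''|\xi_{z_t}(M,n_t)|\lesssim\sum_zX_z\big[HL^2+\Lambda\varphi(V_z)\big].
$$
By Young's inequality, $X_z\varphi(V_z)\lesssim X_z^3+V_z$. Theorem 2 and (19) then bound the expectation by a constant times $HSAL^2+SA\Lambda\lesssim U$.

*Step 4: the term of the sampled model.* For $x\ge1$ and $v>0$, Young's inequality gives
$$
xv^{-2/3}\le x^9+v^{-3/4},\qquad xv^{-1/3}\le x^{9/5}+v^{-3/4}.
$$
Thus $x\varphi(v)/v\lesssim x^9+v^{-3/4}$. Define
$$
Y_k(z)\triangleq\min\{X_z(M_k,n_k(z)),\,C_0L\}^9\;\sigma_z(M_k)^2/\Lambda.
$$
Use (10) for $M_k$, with $v=n_t\sigma_{z_t}(M_k)^2/\Lambda^2$. On $\mathcal G$,
$$
|\xi_{z_t}(M_k,n_t)|\lesssim\frac{HL^2}{n_t}+\frac{\sqrt{\Lambda\,\sigma_{z_t}(M_k)}}{n_t^{3/4}}+Y_k(z_t).\tag{20}
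$$
By (3), the first term sums to at most a constant times $HSAL^3\le U$.

For the second term, (13) gives $\sqrt{\sigma_{z_t}(M_k)}\lesssim\sqrt{\sigma_{z_t}}+\sqrt{\zeta_t}$. Summing pair by pair and using (19),
$$
\mathbb E{\sum}''\frac{\sqrt{\Lambda\sigma_{z_t}}}{n_t^{3/4}}\lesssim\Lambda\,\mathbb E\sum_zV_z^{1/4}\le\Lambda\,\mathbb E\sum_z(1+V_z)\lesssim U.
$$
By Hölder's inequality, (3) and (18),
$$
\mathbb E{\sum}''\frac{\sqrt{\Lambda\zeta_t}}{n_t^{3/4}}\lesssim\Lambda^{1/2}\mathcal Z^{1/4}(SAL)^{3/4}\lesssim U\,(HL^4/\Lambda)^{1/4}\le U,
$$
where the last inequality uses (17).

Only the third term of (20) remains. Put $\Phi_k=\sum_{t\in\text{block }k}Y_k(z_t)$. Since $\tau\le2\Lambda$,
$$
0\le\Phi_k\lesssim H^2L^9.\tag{21}
$$
We must show that $\sum_k\mathbb E\Phi_k\lesssim U$.

*Step 5: change of measure.* Condition on $(\mathcal D_k,M,M_k)$. Let $s_t^+$ be the state produced by step $t$, and put
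$$
q_t=\sqrt{P^k_{z_t}(s_t^+)/P_t(s_t^+)},\qquad\eta_t=\eta(P^k_{z_t},P_t).
$$
Given the past, $q_t$ has mean $1-\eta_t^2/2$ and second moment at most $1$. Let $Q_j$ be the product of the $q_t$ over the first $j$ steps of the block.

Stop this product when it leaves $[1/2,2]$, just before the first step that is not fresh, or at the end of the block, whichever comes first. The stopped value $Q_*$ satisfies
$$
\mathbb EQ_*^2\le1,\qquad1-\mathbb EQ_*\le\mathbb E\sum_{t\text{ fresh in block }k}\eta_t^2.
$$
The second inequality holds because the product is at most $2$ before it is stopped. The first gives $\mathbb E(1-Q_*)^2\le2(1-\mathbb EQ_*)$.

If $Q_\tau<1/2$, then either the block contains a step that is not fresh or $|1-Q_*|\ge1/2$. As in Theorem 3, there are $O(SAL)$ blocks of the first kind. Remove the conditioning and apply Markov's inequality, (13) and (3):
$$
\sum_k\Pr(Q_\tau<1/2\text{ in block }k)\lesssim SAL+\mathbb E\sum_{t\text{ fresh}}\eta_t^2\lesssim S^2AL^2.\tag{22}
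$$

Let $d_z(\bar M)$ be the expected number of visits to $z$ when the policy of $\bar M$ is run in $\bar M$ for $\tau$ steps from $s_0$. On state paths that are possible under $M$, the variable $Q_\tau^2$ is the likelihood ratio of $M_k$ to $M$. Therefore
$$
\mathbb E[\Phi_k\mathbf 1\{Q_\tau\ge1/2\}]\le4\,\mathbb E[\Phi_kQ_\tau^2]\le4\,\mathbb E\sum_zd_z(M_k)Y_k(z).
$$
The last sum is a function of $(M_k,\mathcal D_k)$, so (2) lets us replace $M_k$ by $M$. Both $d_z(M)$ and $\sigma_z$ depend only on $M$. By Theorems 2 and 1,
$$
\mathbb E\sum_zd_z(M_k)Y_k(z)\le\frac1\Lambda\,\mathbb E\sum_zd_z(M)\,\sigma_z^2\,\mathbb E[X_z^9\mid M]\lesssim\frac{H\tau}\Lambda.
$$
Combining this with (21), (22) and (17),
$$
\sum_k\mathbb E\Phi_k\lesssim HT/\Lambda+H^2S^2AL^{11}\lesssim U.\qquad∎
$$

**Remark 2.** Restarts are used only to make $d_z(M)$ a function of $M$ alone. In the continuing version, the first state of a block may itself be correlated with the noise.

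## V. Regret Results

For the first two examples, let the horizon $T_0$ be arbitrary. If $T_0<HSA$, the regret is at most $T_0\le\sqrt{HSAT_0}$. Otherwise choose
$$
\tau=\Big\lceil\sqrt{HT_0/(SA)}\Big\rceil,\qquad K=\lceil T_0/\tau\rceil.\tag{23}
$$
Then $H\le\tau\le T_0$, $T_0\le T\le T_0+\tau$ and $\Lambda/2\le\tau\le2\Lambda$. In particular, $HK\le2U$ and $\tau SA\le2U$. Stopping at $T_0$ instead of $T$ changes the regret by at most $\tau\lesssim U$. Write $L_0=\log(eHSAT_0)$, so that $L\lesssim L_0$.

### Example 1: weakly communicating MDPs

Take any prior on weakly communicating MDPs with bias span at most $H$. By Theorem 3, continuing posterior sampling with period (23) satisfies
$$
\mathbb E\Big[T_0g-\sum_{t\le T_0}R_t\Big]\lesssim L_0\sqrt{HSAT_0}+HS^2AL_0^2.
$$
Up to logarithms, the leading term is smaller than the bound in [10] by a factor $\sqrt{HS}$.

### Example 2: the minimax regret of communicating MDPs

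Let $\mathcal M$ be the class of MDPs with $S$ states, $A$ actions and diameter at most $D$, where $D\ge1$. Set $H=D$. No reset is available, so the learner travels to $s_0$ before each block by the following *return routine*.

The routine keeps its own samples, which are not used in the posterior. A pair is *settled* once the routine has tried it $n_0=\lceil CD^2SL\rceil$ times. For a settled pair, let $\widetilde P_z$ be the empirical law of those first $n_0$ transitions. For any other pair, let $\widetilde P_z$ be the point mass at $s_0$. The routine follows a policy that minimizes the expected time to reach $s_0$ under the current $\widetilde P$.

**Theorem 5.** *For every prior on $\mathcal M$, posterior sampling with period (23) and the return routine satisfies*
$$
\mathbb E\Big[T_0g-\sum_{t\le T_0}R_t\Big]\le C\sqrt{DSAT_0}+CD^3S^2AL_0^{12}.\tag{24}
$$
*There is also a single strategy that satisfies (24) in every fixed model of $\mathcal M$. If $S,A\ge10$, $D\ge20\log_AS$ is an integer, and $T_0\ge D^5S^3AL_0^{24}$, then*
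$$
0.015\sqrt{DSAT_0}\;\le\;\inf_{\text{strategies}}\;\sup_{M\in\mathcal M}\;\mathbb E_M\Big[T_0g-\sum_{t\le T_0}R_t\Big]\;\le\;2C\sqrt{DSAT_0}.
$$

*Proof.* We first bound the time spent returning. Divide it into phases, each ending when $s_0$ is reached or an unsettled pair is tried. There are at most $K+SAn_0$ phases, and $\widetilde P$ is constant within each.

Call a phase *accurate* if, at its start, every settled pair satisfies $\|\widetilde P_z-P_z\|_1\le1/(4D)$. Since $\|p-q\|_1\le2\eta(p,q)$, the proof of Theorem 2 shows that all phases are accurate with probability at least $1-1/T$.

Consider an accurate phase. Let $\phi\le D$ be the least expected time to reach $s_0$ in $M$. For each $s\ne s_0$, some action satisfies
$$
\phi(s)=1+P_{s,a}\phi\ge3/4+\widetilde P_{s,a}\phi.
$$
Hence the least expected time $\psi$ under $\widetilde P$ is at most $4D/3$. Whenever the routine chooses a settled pair $(s,a)$,
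$$
P_{s,a}\psi\le\widetilde P_{s,a}\psi+1/3=\psi(s)-2/3.
$$
By optional stopping, the phase has expected length at most $2D+1$. If $W$ is the number of return steps among the first $T_0$ steps, then
$$
\mathbb EW\le(2D+1)(K+SAn_0)+1\lesssim U+D^3S^2AL.
$$

Generate the blocks and the return routine from separate lists of outcomes. The $K$ blocks then have exactly the law of the restarted version, and the learner executes their first $T_0-W$ steps. Its regret exceeds that of the $K$ complete blocks by at most $2W+\tau$. Theorem 4 gives (24).

For the second claim, let the learner replace each observed reward $R$ by a Bernoulli variable with mean $R$. This preserves $g$, the diameter and the expected rewards. There are then finitely many deterministic strategies for $T_0$ steps, and their mixtures form a compact simplex.

Fix the initial state and a finite set of models. By (24), every prior on this set admits a strategy whose Bayesian regret obeys the bound. Von Neumann's minimax theorem gives one mixture that obeys it in every model of the set. For each model, the mixtures obeying the bound form a closed set. These sets have the finite intersection property, so some mixture lies in all of them.

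The condition on $T_0$ makes the second term of (24) at most the first. The lower bound is Theorem 5 of [2]. It states that for $S,A\ge10$, $D\ge20\log_AS$ and $T_0\ge DSA$, every strategy has expected regret at least $0.015\sqrt{DSAT_0}$ on some MDP in $\mathcal M$, from any initial state. ∎

### Example 3: episodic MDPs

Consider $K$ episodes of length $H$, with a fixed initial state, $S_0$ states per stage, and stage-dependent rewards and transitions. Include the stage in the state and add an absorbing final state with zero reward. Then $S=HS_0+1$, and (1) holds with $g=0$ and $u$ the optimal value function.

With $\tau=H$, our procedure is exactly the posterior sampling algorithm of [8], [9]. Here $b=0$ and $T=KH$. If $\tau>2\Lambda$, then $K<SA$ and the regret is at most $HK\le U$. Otherwise Theorem 4 applies. In both cases, for every prior,
$$
\mathcal R\lesssim\sqrt{H^3S_0AK}+H^5S_0^2AL^{12}.
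$$
The leading term has the order of the minimax lower bound of Domingues et al. [23], with no logarithmic factor.

## VI. Conclusions

We have determined the minimax expected regret of communicating MDPs up to a universal constant, for horizons beyond a polynomial threshold. Posterior sampling with restarts attains this order under every prior. The proof separates a first-order error, governed by one sensitivity direction per pair, from a remainder whose variance is bounded by the error itself.

The results have three limitations. The additive terms are not optimized, so the exact order at short horizons is not determined. The prior-free strategy in Theorem 5 comes from duality and is not shown to be efficiently computable. Finally, when only the bias span is bounded and restarts are expensive, one logarithmic factor remains.

## References

[1] H. Li, X. Xu, Y. Peng and C.-H. Chen, "Efficient sampling for selecting important nodes in random network," arXiv:1901.03466, 2019.

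[2] T. Jaksch, R. Ortner and P. Auer, "Near-optimal regret bounds for reinforcement learning," *JMLR*, vol. 11, 2010.

[3] Z. Zhang and X. Ji, "Regret minimization for reinforcement learning by evaluating the optimal bias function," *NeurIPS*, 2019.

[4] V. Boone and Z. Zhang, "Achieving tractable minimax optimal regret in average reward MDPs," *NeurIPS*, 2024.

[5] G. Zamir, M. Zurek and Y. Chen, "Optimal variance-dependent regret bounds for infinite-horizon MDPs," arXiv:2603.23926, 2026.

[6] M. G. Azar, I. Osband and R. Munos, "Minimax regret bounds for reinforcement learning," *ICML*, 2017.

[7] Z. Zhang, Y. Chen, J. D. Lee and S. S. Du, "Settling the sample complexity of online reinforcement learning," arXiv:2307.13586, 2023.

[8] M. Strens, "A Bayesian framework for reinforcement learning," *ICML*, 2000.

[9] I. Osband, D. Russo and B. Van Roy, "(More) efficient reinforcement learning via posterior sampling," *NIPS*, 2013.

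[10] Y. Ouyang, M. Gagrani, A. Nayyar and R. Jain, "Learning unknown Markov decision processes: A Thompson sampling approach," *NIPS*, 2017.

[11] I. Osband and B. Van Roy, "Why is posterior sampling better than optimism for reinforcement learning?" *ICML*, 2017.

[12] D. Tiapkin et al., "Optimistic posterior sampling for reinforcement learning with few samples and tight guarantees," *NeurIPS*, 2022.

[13] Y. Xu, X. Wei and C. Chen, "OPSRL-SSP: Optimistic posterior sampling for stochastic shortest path with minimax-optimal regret," arXiv:2611.11337, 2026.

[14] J.-Y. Audibert and S. Bubeck, "Minimax policies for adversarial and stochastic bandits," *COLT*, 2009.

[15] S. Bubeck and C.-Y. Liu, "Prior-free and prior-dependent regret bounds for Thompson sampling," *NIPS*, 2013.

[16] M. Zurek and Y. Chen, "Bellman residual bracketing: Resolving the sample complexity of discounted and average-reward RL," arXiv:2611.19566, 2026.

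[17] "Horizon-free tabular reinforcement learning is harder than contextual bandits," arXiv:2612.21737, 2026.

[18] L. Chen, M. Jafarnia-Jahromi, R. Jain and H. Luo, "Implicit finite-horizon approximation and efficient optimal algorithms for stochastic shortest path," *NeurIPS*, 2021.

[19] D. J. Foster, S. M. Kakade, J. Qian and A. Rakhlin, "The statistical complexity of interactive decision making," arXiv:2112.13487, 2021.

[20] R. I. Brafman and M. Tennenholtz, "R-max: A general polynomial time algorithm for near-optimal reinforcement learning," *JMLR*, vol. 3, 2002.

[21] S. Bubeck, O. Dekel, T. Koren and Y. Peres, "Bandit convex optimization: $\sqrt T$ regret in one dimension," *COLT*, 2015.

[22] M. L. Puterman, *Markov Decision Processes*, Wiley, 1994, Chapters 8–9.

[23] O. D. Domingues, P. Ménard, E. Kaufmann and M. Valko, "Episodic reinforcement learning in finite MDPs: Minimax lower bounds revisited," *ALT*, 2021.
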